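\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\M}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Local topology of area-minimizing currents]{The local topology of
area-minimizing currents: a Chang--Micallef--White theorem in all dimensions}
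\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an $n$-dimensional locally area-minimizing rectifiable current in an
open subset of $\R^{n+m}$. We prove that the topological description of
singularities given for $n=2$ by Chang and Micallef--White holds for every $n$,
outside a closed set of topological dimension at most $n-3$. Near each of the
other singular points we have:
\begin{itemize}
\item[1.] \emph{Regularity of the singular set}: the whole singular set is an
$(n-2)$-dimensional $C^{1,\mu}$ submanifold.
\item[2.] \emph{Decomposition into disks}: $T$ is a finite sum of topological
$n$-disks with $C^{1,\mu}$ parameterizations, which are smooth and pairwise
disjoint away from this submanifold.
\end{itemize}
Nothing is assumed about densities, branching orders, or the multiplicities of
tangent cones and tangent functions. The proof separates the sheets of $T$ in
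finitely many stages, and ends with a unique continuation theorem for sheets that
merge to infinite order along a submanifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n,m\ge2$. We call a current \emph{minimizing} in an open subset of
$\R^{n+m}$ if it is $n$-dimensional, integer rectifiable, locally
area-minimizing and without boundary there. This paper concerns the shape of such
a current $T$ in a full neighborhood of a singular point.

\subsection{Historical context}
Almgren \cite{Alm} proved that $\sing T$ has Hausdorff dimension at most $n-2$;
see also De~Lellis--Spadaro \cite{DS}. For $n=2$ much more is known. Tangent
cones are unique (White \cite{Whi}), singular points are isolated, and near each
of them $T$ is a finite sum of branched disks meeting only at that point (Chang
\cite{Cha}, De~Lellis--Spadaro--Spolaor \cite{DSS}). Micallef and White
\cite{MW} determined how the sheets of these disks separate.

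For $n\ge3$, Krummel--Wickramasekera \cite{KW1,KW2,KW3,KW4} and, independently,
De~Lellis, Minter and Skorobogatova (see \cite{DMS}) proved that $\sing T$ is
countably $(n-2)$-rectifiable and that the tangent cone is unique
$\mathcal H^{n-2}$-a.e. The papers \cite{KW3,KW4} also give, at a.e.\ branch
point, a unique tangent function. This is the leading term in the separation of
the sheets. They conclude that $T$ is a disk near a branch point of density $q$
under two conditions \cite[Theorem~A]{KW3}: the branching order is $p/q$ with
$p,q$ coprime, and the density $q$ branch points of at least that order project
onto an $(n-2)$-ball. The first condition ensures that the leading term alone
separates all the sheets. The case of a tangent function of higher multiplicity
is raised as an open question in \cite[Remark~1.3(iii)]{KW3}.

\subsection{The present work}
We treat all multiplicities, and branch points and other singular points
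together.

\begin{definition}\label{ordinary}
A point $Z\in\sing T$ is \emph{ordinary} if there are a neighborhood $O$ of $Z$
and $\mu\in(0,1)$ such that:
\begin{itemize}
\item[(i)] $\Gamma=\sing T\cap O$ is an embedded $(n-2)$-dimensional $C^{1,\mu}$
submanifold;
\item[(ii)] in $O$ we have $T=\sum_{j=1}^Jm_j\llbracket M_j\rrbracket$, with
positive integers $m_j$ and $M_i\cap M_j\cap O=\Gamma$ for $i\neq j$;
\item[(iii)] after a rigid motion depending on $j$, $M_j$ is the image of an
injective $C^{1,\mu}$ map
\[
 (w,y)\longmapsto\big(g_j(y)+w^{q_j},\,y,\,f_j(w,y)\big)
 \in\C\times\R^{n-2}\times\R^m
\]
defined on a product of balls in $\C\times\R^{n-2}$, where $q_j\ge1$ is an
integer. Within $O$, the image of $\{w=0\}$ is $\Gamma$ and $M_j\setminus\Gamma$
is a smooth embedded minimal submanifold.
\end{itemize}
\end{definition}

\begin{theoremA}
Let $T$ be minimizing in an open subset of $\R^{n+m}$. The relatively closed set
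$\mathcal X$ of singular points that are not ordinary has topological dimension
at most $n-3$.
\end{theoremA}

For $n=2$ this says that $\mathcal X$ is empty, which is Chang's theorem. A
closed set of dimension at most $n-3$ is nowhere dense in any $(n-2)$-manifold,
so we also obtain the following.

\begin{corollary}\label{cor}
If $\Gamma\subset\sing T$ is a topological $(n-2)$-manifold, then ordinary points
form a dense open subset of $\Gamma$. If $n=3$, then $\sing T$ is the union of a
totally disconnected closed set and of $C^1$ curves consisting of ordinary
points.
\end{corollary}

The proof also shows that tangential sheets separate at an exact rational power
of the distance to the singular set (Theorem~\ref{flat}).

\subsection{The exceptional set}
The number $n-3$ is optimal. Indeed, the product of $\R^{n-3}$ with a
three-dimensional minimizing cone having an isolated singularity has no ordinary
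points.

Corollary~\ref{cor} answers the question of \cite{KW3} on a dense open subset of
any manifold of branch points, and this restriction is necessary. Consider
\[
 \{(w^4,\,y,\,w^6+yw^7):w,y\in\C\}\subset\C^3 .
\]
This variety is irreducible at $0$. Each point of the $y$-axis has density $4$,
branching order $3/2$ and a tangent function of multiplicity $2$, so the
projection condition holds. But two sheets cross along $\{y=0\}$, so $0$ is not
ordinary.

We do not prove that $\mathcal H^{n-2}(\mathcal X)=0$. Any improvement from
topological to Hausdorff dimension would have to use more than smoothness of the
ambient metric, in view of the fractal singular sets constructed by Liu
\cite{Liu}.

\subsection{Methods and their sources}
Suppose $\mathcal X$ has dimension $n-2$. We find a piece $K$ of it which is
close to an $(n-2)$-plane at all scales and has no gaps. Off $K$ we divide $T$
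into groups of sheets. If some group has thickness of finite order, a frequency
function gives cylindrical blow-ups, and we show that the group splits further
along an open part of $K$. This can happen only finitely often. At the end every
group has thickness of infinite order, and a Carleman inequality shows that it is
a single smooth sheet.

Center manifolds and frequency functions are due to Almgren, and the scheme of
successive separation is Chang's. Our center manifolds need no refinement
procedure: they are glued from exact minimal graphs on balls of prescribed size.
Comparison with exact minimal graphs is used in \cite{BD,BDF}, and \cite{BD}
proves unique continuation for a minimizing current having infinite order contact
with one at a point. Carleman inequalities for $Q$-valued maps were derived from
inner and outer variations in \cite{HS}. Our weight resembles that of \cite{Maz},
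and the iteration with summable losses of radius follows an idea in \cite{Sze}.
The truncation of the frequency comes from \cite{CSS,FRS}. The use of the absence
of gaps to obtain decay goes back to Simon \cite{Sim}.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the results we quote and proves a topological
lemma. Section~\ref{s:graph} compares a minimizing current with a minimal graph.
Section~\ref{s:center} constructs center manifolds. Unique continuation is proved
in Section~\ref{s:uc}. Sections~\ref{s:freq} and~\ref{s:split} treat the case of
finite order. Section~\ref{s:main} proves Theorem~A.

\section{Preliminaries}\label{s:prelim}

We write $X=(x,z)\in\R^n\times\R^m$ and $\pi(X)=x$. Balls in $\R^{n+m}$ and
$\R^n$ are $\bB_\rho(X)$ and $B_\rho(x)$, and $\bC_\rho(x)=B_\rho(x)\times\R^m$.
The orientation of $T$ is $\vec T$, and $S$ is the orthogonal projection onto its
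tangent plane.

A \emph{minimal graph} is a smooth solution $\varphi$ of the minimal surface
system with $|D\varphi|\le\epsilon_0$. Here $\epsilon_0$ is small, depending on
$n,m$ and the mass bound. We use the standard interior estimates. In particular,
the $L^1$ norm of the difference of two minimal graphs bounds all derivatives of
that difference on smaller balls.

\subsection{Quoted results}

\begin{theorem}[\cite{Alm,DS}]\label{almgren}
\begin{itemize}
\item[(a)] Let $T$ be minimizing in $\bC_1$, with bounded support,
$\pi_\#T=Q\llbracket B_1\rrbracket$ and small excess $E=\|T\|(\bC_1)-Q|B_1|$.
Then in $\bC_{3/4}$, outside a set of mass $CE^{1+\gamma_0}$, $T$ is the graph of
a $Q$-valued map with Lipschitz constant at most $CE^{\gamma_0}$. Here $C$ and
$\gamma_0\in(0,1)$ depend on $n,m,Q$.
\item[(b)] A Dirichlet minimizing $Q$-valued map $v$ is continuous and satisfies
$\int_{B_{s\rho}}|Dv|^2\le Cs^{n-2+2\kappa}\int_{B_\rho}|Dv|^2$ for $s\le1$, with
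$\kappa=\kappa(n,m,Q)\in(0,1)$. Off a closed set of Hausdorff dimension at most
$n-2$, it is locally a sum of harmonic functions whose graphs are disjoint or
equal.
\item[(c)] $\sing T$ has Hausdorff dimension at most $n-2$.
\end{itemize}
\end{theorem}

We say that $T$ \emph{decays uniformly} on $F\subset\spt T$ if there are
$C,\mu,\rho_0>0$ and $n$-planes $P_Z$ such that
\[
 \int_{\bB_\rho(Z)}\dist^2(X,Z+P_Z)\,d\|T\|\le C\rho^{n+2+2\mu}
 \qquad(Z\in F,\ \rho\le\rho_0).
\]
This property passes to the closure of $F$.

A set $K$ in a Euclidean space is \emph{$\epsilon$-flat near $Z_0$} if there is
$\rho_0>0$ such that, for each $Z\in K\cap\bB_{\rho_0}(Z_0)$ and $\rho\le\rho_0$,
the set $K\cap\bB_\rho(Z)$ lies within $\epsilon\rho$ of an $(n-2)$-plane $L$
through $Z$. It is so \emph{without gaps} if also $L\cap\bB_{\rho/2}(Z)$ lies
within $\epsilon\rho$ of $K$. For small $\epsilon$, a closed subset of an
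$(n-2)$-dimensional $C^1$ submanifold which is $\epsilon$-flat without gaps is
open in that submanifold. To see this, consider a ball in the complement which
touches the set.

\begin{theorem}[Krummel--Wickramasekera]\label{kw}
Let $T$ be minimizing and let $q\ge2$ be an integer.
\begin{itemize}
\item[(a)] {\rm(\cite[Theorem~1.1]{KW1})} Given $\epsilon>0$, each point of
density $q$ has a neighborhood $O$ such that
$O\cap\{\Theta\ge q\}=F_1\cup F_2$, where $T$ decays uniformly on $F_1$ and
$\{\Theta\ge q\}$ is $\epsilon$-flat near each point of $F_2$.
\item[(b)] {\rm(\cite[Theorem~1.1]{KW2}, see \cite[Theorem~X]{KW3})} The density
is an integer at $\mathcal H^{n-2}$-a.e.\ point. Moreover
$\sing T=\mathcal B\cup\mathcal S$, with the following properties. Near each
$Z\in\mathcal B$, $T$ decays uniformly on
$\mathcal B\cap\{\Theta=\Theta(Z)\}$. At $\mathcal H^{n-2}$-a.e.\ point of
$\mathcal S$, the tangent cone is unique and is supported on two or more planes,
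any two of which intersect in the same $(n-2)$-plane.
\end{itemize}
\end{theorem}

Let $\mathcal C_q$ be the class of unions $\bS$ of between $2$ and $q$ linear
$n$-planes, any two of which intersect in the same $(n-2)$-plane $V(\bS)$. With a
small $a=a(n,q)>0$, set
\[
 \rho^{n+2}\,\mathbb E(\bS,\rho)=\int_{\bB_\rho}\dist^2(X,\bS)\,d\|T\|
 +\int_{\bS\cap\bB_\rho\cap\{\dist(\cdot,V(\bS))>a\rho\}}\dist^2(X,\spt T)\,
 d\mathcal H^n .
\]

\begin{theorem}[{\cite[Theorem~2.5]{DMS}; compare \cite{KW2}}]\label{dms}
There are $\epsilon_1,\vartheta\in(0,1)$ and $C$, depending on $n,m,q$, with the
following property. Let $T$ be minimizing in $\bB_{7\sqrt n}$ with
$\|T\|(\bB_1)\le(q+\frac12)|B_1|$. Let $\bS\in\mathcal C_q$ satisfy
\[
 \mathbb E(\bS,1)\le\epsilon_1^2\inf_{P}\int_{\bB_1}\dist^2(X,P)\,d\|T\|,
\]
the infimum being over $n$-planes. Suppose each point of $V(\bS)\cap\bB_{1/2}$ is
within $\epsilon_1$ of $\{\Theta\ge q\}$. Then some $\bS'\in\mathcal C_q$
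satisfies $\mathbb E(\bS',\vartheta)\le\frac14\mathbb E(\bS,1)$ and
$\dist_{\mathcal H}^2(\bS\cap\bB_1,\bS'\cap\bB_1)\le C\,\mathbb E(\bS,1)$.
\end{theorem}

\subsection{Flat sets of full topological dimension}
From now on ``dimension'' means topological dimension. Call a nonempty locally
compact set \emph{thick} if each nonempty relatively open subset of it has
dimension $n-2$. Such subsets have positive $\mathcal H^{n-2}$ measure. By the
countable sum theorem, every locally compact subset of Euclidean space of
dimension $n-2$ contains a compact thick set. See \cite{HW} for both facts.

\begin{lemma}\label{nogaps}
Let $K\subset\R^N$ be thick, $N\ge n$, and let $\epsilon$ be small in terms of
$N$. If $K$ is $\epsilon$-flat near $Z_0\in K$, then it is $\epsilon$-flat
without gaps near some $Z_1\in K$, which can be taken arbitrarily close to $Z_0$.
\end{lemma}

\begin{proof}
If $n=2$, then $Z_0$ is isolated and there is nothing to prove. Otherwise put
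$j=N-n+1$. By Alexandrov's theorem \cite{Ale}, there are an open ball $U$
arbitrarily close to $Z_0$ and a $j$-cycle $c$ in $U\setminus K$ that does not
bound there.

For $Z,\rho,L$ as in the definition of flatness, the set
$W(Z,\rho)=\bB_\rho(Z)\cap\{\dist(\cdot,L)>\epsilon\rho\}$ misses $K$. It
deformation retracts onto a $j$-sphere normal to $L$. Say that $(Z,\rho)$
\emph{links} if $\bB_\rho(Z)\subset U$ and this sphere does not bound in
$U\setminus K$.

We first find a pair that links. Dilate a periodic triangulation of $\R^N$ by a
small factor $s$. Then $c$ is homologous in $U\setminus K$ to $\partial b$, where
$b$ is a simplicial chain in a compact subset of $U$ independent of $s$. This
remains true if each vertex is moved by at most $s$. To each simplex $\Delta$ of
$b$ that could then meet $K$, assign $Z_\Delta\in K$ so that $\Delta$ stays in
$\bB_\rho(Z_\Delta)$, where $\rho=C(N)s$. Let $L_\Delta$ be the corresponding
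plane.

Move the vertices one at a time, as follows. In each $j$-face of each such
$\Delta$, we require each vertex to have distance at least $c(N)s$ from the
affine hull of $L_\Delta$ and the earlier vertices of that face. This is
possible, since a vertex need only avoid thin neighborhoods of boundedly many
hyperplanes. Then $\partial\Delta$ has distance at least $c'(N)s$ from
$L_\Delta$, so it lies in $W(Z_\Delta,\rho)$ if $\epsilon$ is small. Since
$\partial b$ does not bound in $U\setminus K$, one of these pairs links. Call it
$(Z_1,\rho_1)$.

If $(Z,\rho)$ links, every normal disk centered on $L\cap\bB_{3\rho/4}(Z)$ with
boundary in $W(Z,\rho)$ meets $K$. So there are no gaps at this scale. It follows
that, for $Z'\in K\cap\bB_{\rho/4}(Z)$ and $\rho'\in[\rho/4,\rho/2]$, the plane
of $(Z',\rho')$ is $C\epsilon\rho$-close to $L$ in $\bB_\rho(Z)$. The two normal
spheres are therefore homotopic in $U\setminus K$, and $(Z',\rho')$ links. By
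induction, all pairs with $Z\in K\cap\bB_{\rho_1/4}(Z_1)$ and $\rho\le\rho_1/2$
link.
\end{proof}

\section{Estimates for a minimizing current relative to a minimal graph}
\label{s:graph}

The errors in this section are powers of the distance from $T$ to a minimal
graph. That distance may be far smaller than the distance from $T$ to any plane.
Constants depend on $n,m,Q$ and a mass bound $\Lambda$.

\begin{lemma}\label{higher}
There is $\gamma\in(0,1)$ with the following property. Let $T$ be minimizing in
$\bB_2$ with mass at most $\Lambda$. Let $\vec P$ be a $1$-Lipschitz field of
oriented $n$-planes, with projections $P$. Put $\delta=|\vec T-\vec P|$ and
$e^2=\int_{\bB_2}|S-P|^2d\|T\|$. If $\int_{\bB_2}\delta^2d\|T\|$ is small enough,
then
\[
 \int_{\bB_1}\delta^2\,d\|T\|\le Ce^2,\qquad
 \int_{\bB_1}\delta^3\,d\|T\|\le Ce^{2+\gamma}.
\]
\end{lemma}

\begin{proof}
Suppose first that $\vec P$ is constant, say horizontal, and that
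$E=\int_{\bB_1}\delta^2$ is small. By compactness, $\spt T\cap\bB_{7/8}$ is close
to boundedly many horizontal planes. So for some $s\in(\frac13,\frac12)$, the
part of $T$ in $\{|x|<\frac12,\ |z|<s\}$ has no boundary in $\bC_{1/2}$. If its
degree is $0$, it has small mass and misses $\bB_{1/4}$. Otherwise
Theorem~\ref{almgren}(a) applies. In both cases
\begin{equation}\label{cubic}
 \int_{\bB_{1/4}}\delta^3\le CE^{1+\gamma_0}.
\end{equation}

In general, for a.e.\ $X\in\bB_1$ with $\delta(X)>0$ there is a largest
$\lambda\le1$ such that $\int_{\bB_\lambda(X)}\delta^2\ge\lambda^{n+1}$. By
hypothesis $\lambda$ is small. By maximality,
$\int_{\bB_{20\lambda}(X)}\delta^2\le C\lambda^{n+1}$. Apply \eqref{cubic} in
this ball with the constant plane $\vec P(X)$ to get
$\int_{\bB_{5\lambda}(X)}\delta^3\le C\lambda^{n+1+\gamma_0}$. Since
$\delta^2\le C|S-P|^2+C\delta^3$, it follows that
$\lambda^{n+1}\le C\int_{\bB_\lambda(X)}|S-P|^2$. A disjoint Vitali subfamily
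thus has $\sum\lambda_i^{n+1}\le Ce^2$. Summing over the enlarged balls gives
both estimates, with $\gamma=2\gamma_0/(n+1)$.
\end{proof}

Let $T$ be minimizing in $\bC_1$, with bounded support and
$\pi_\#T=Q\llbracket B_1\rrbracket$. Its \emph{average} $\bar u\in L^1$ is
defined by $Q\int\bar u\,\chi\,dx=T(z\chi(x)\,dx)$. Given a minimal graph
$\varphi$, let $\vec P(x,z)$ be its tangent plane over $x$, and put
$\mathsf J=\langle dx,\vec T\rangle$. For $\chi\in C^1(\R^m)$, let $F_\chi$ be
the density of $\pi_\#(\chi(z-\varphi)\mathsf J\|T\|)$. Since $\partial T=0$,
\begin{equation}\label{bv}
 DF_\chi=\pi_\#\big(D\chi(z-\varphi)\,\mathsf M\,\|T\|\big).
\end{equation}
Here $\mathsf M$ is an $m\times n$ matrix, linear in $\vec T$, with
$|\mathsf M|\le C\delta$. Where the tangent plane of $T$ has slope
$D\varphi+\mathsf B$, we have $\mathsf M=\mathsf J\mathsf B$.

Near a smooth $n$-manifold $\M$ we use the following notation. The nearest point
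projection is $p$, and $\zeta=X-p(X)$. The projection onto $T_{p(X)}\M$ is $P$.
We put $\cQ=PS^\perp P$ and $\theta^2=\operatorname{tr}\cQ=\frac12|S-P|^2$. The
second fundamental form is $A$, its trace is $\bH$, and $A_\zeta$ is the shape
operator. From $Dp=(I-A_\zeta)^{-1}P$ we get
\begin{equation}\label{divz}
 \dv_S\zeta=\theta^2-\bH\cdot\zeta+O\big(|A||\zeta|\theta^2+|A|^2|\zeta|^2\big).
\end{equation}

\begin{lemma}\label{graph}
Let $T$ and $\varphi$ be as above, with $\|T\|(\bC_1)\le\Lambda$ and
$|z-\varphi|\le\epsilon_0$ on $\spt T$. Put $h^2=\int|z-\varphi|^2d\|T\|$.
\begin{itemize}
\item[(a)] In $\bC_{7/8}$ we have $\sup_{\spt T}|z-\varphi|\le Ch$,
$\int\delta^2\le Ch^2$ and $\int\delta^3\le Ch^{2+\gamma}$.
\item[(b)] There is a solution $\varphi'$ of the minimal surface system on
$B_{1/2}$ with $\|\varphi'-\varphi\|_{C^5}\le Ch$ and
$\|\bar u-\varphi'\|_{L^1}\le Ch^2$.
\end{itemize}
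\end{lemma}

\begin{proof}
(a) Take $\M=\operatorname{graph}\varphi$. By \eqref{divz},
$\Delta_T|\zeta|^2\ge\theta^2-C|\zeta|^2$ in the interior. The mean value
inequality gives the supremum bound, and a cutoff function gives
$\int\theta^2\le Ch^2$. As $\epsilon_0\to0$, vertical translates of $T$ converge
to $Q\llbracket B_1\rrbracket$, locally with their masses. So $\int\delta^2$ is
small in the interior, and Lemma~\ref{higher} applies on a finite cover.

(b) Let $\mathcal A$ be the area integrand for graphs. For a vertical field
$\chi(x)$, Taylor expansion in the tangent plane gives
\[
 \dv_S\chi=\mathsf J\,D\mathcal A(D\varphi)\cdot D\chi
 +D^2\mathcal A(D\varphi)[\mathsf M,D\chi]+O(\delta^2|D\chi|).
\]
Integrate against $\|T\|$. The left side gives $0$ because $T$ is stationary. The
first term on the right gives $0$ because $\varphi$ is minimal. Put
$w=\bar u-\varphi$ and $\mathcal L=\dv(D^2\mathcal A(D\varphi)D\,\cdot)$. By
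\eqref{bv} and (a),
\[
 \Big|\int w\cdot\mathcal L\chi\Big|\le Ch^2\sup|D\chi|
 \qquad(\spt\chi\subset B_{7/8}).
\]
Let $\phi\in C_c^\infty(B_{7/8})$ equal $1$ on $B_{3/4}$, and let
$\mathcal L^{-1}$ solve the Dirichlet problem on $B_{7/8}$. The functional
$f\mapsto\int w\cdot\mathcal L(\phi\mathcal L^{-1}f)$ has norm at most $Ch^2$ on
$L^{2n}$. So it is represented by a function $w_1$ with
$\|w_1\|_{L^1}\le Ch^2$. The function $w_2=w-w_1$ satisfies $\mathcal Lw_2=0$ in
$B_{3/4}$ and $\|w_2\|_{L^1}\le Ch$. By the implicit function theorem, the
minimal surface system on $B_{2/3}$ with boundary values $\varphi+w_2$ has a
solution $\varphi'=\varphi+w_2+O(h^2)$.
\end{proof}

Next we show that blow-ups converge in the Hausdorff sense. Steps 1 and 2 below
adapt \cite[Lemmas~4.6 and~4.7]{KW3} to exact minimal graphs.

\begin{lemma}\label{blowup}
Let $T_k,\varphi_k$ be as in Lemma~\ref{graph}, with $h_k\le Ce_k$ and
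$0<e_k\to0$. Suppose $D\varphi_k$ converges uniformly to a constant matrix
$\mathsf B_0$. Put $\Psi_k(x,z)=(x,(z-\varphi_k(x))/e_k)$. Along a subsequence
there is a $Q$-valued map $v$ on $B_{1/2}$ such that:
\begin{itemize}
\item[(a)] $v$ is Dirichlet minimizing for the metric
$I+\mathsf B_0^T\mathsf B_0$ on $\R^n$ and a constant metric on $\R^m$;
\item[(b)] over $B_{1/2}$, the measures $\Psi_{k\#}(\mathsf J\|T_k\|)$ converge
to $\sum_i(\mathrm{id},v_i)_\#dx$, and the sets $\Psi_k(\spt T_k)$ converge
locally in the Hausdorff sense to the graph of $v$;
\item[(c)] if the vector
$Y_k=\big(x-x',\,D\varphi_k(x)(x-x')+\alpha(z-\varphi_k(x))\big)$ satisfies
$\int_{\bC_{1/2}}|S^\perp Y_k|\,d\|T_k\|=o(e_k)$, then $v$ is homogeneous of
degree $\alpha$ about $x'$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) and (b) we may rotate so that $\mathsf B_0=0$. In the limit this changes
$\Psi_k$ only by linear isomorphisms of the two factors.

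\emph{Step 1: harmonic approximation.} In this step we use only that
$\int\delta^2\le Ce_k^2$ and $D\varphi_k\to0$ on a cylinder, and we work on
smaller cylinders. By Lemma~\ref{higher}, $\int\delta^3\le Ce_k^{2+\gamma}$.
Hence the maximal function of $\pi_\#(\delta^2\|T_k\|)$ exceeds
$s=e_k^{\gamma/2}$ only on a set of measure at most
$Cs^{-3/2}\int\delta^3=o(e_k^2)$. The mass of $T_k$ over this set is also
$o(e_k^2)$.

The Lipschitz approximation \cite[Proposition~3.2]{DS} does not need minimality.
Apply it to the image of $T_k$ under $(x,z)\mapsto(x,z-\varphi_k)$. Off the set
just described, $T_k$ is then the graph of $\varphi_k+v_k$, where
$\operatorname{Lip}v_k\le Cs^{1/2}$ and $\int|Dv_k|^2\le Ce_k^2$.

For any $Q$-valued $v'$ with $\operatorname{Lip}v'=o(1)$, the area of the graph
of $\varphi_k+v'$ is
\[
 Q\int\mathcal A(D\varphi_k)+\int D\mathcal A(D\varphi_k)\cdot\sum_iDv_i'
 +\big(\tfrac12+o(1)\big)\int|Dv'|^2 .
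\]
The middle term depends only on the boundary values of $v'$. On a suitable
cylinder, the slices of $T_k$ and of the graph of $\varphi_k+v_k$ differ by a
cycle of mass $o(e_k^2)$, and this cycle bounds mass $o(e_k^2)$. By minimality of
$T_k$, no such $v'$ agreeing with $v_k$ outside a fixed smaller ball lowers the
energy by more than $o(e_k^2)$. The concentration-compactness and interpolation
results \cite[Propositions~4.3 and~4.4]{DS} now apply exactly as in
\cite[Theorem~5.2]{DS}. They show that, along a subsequence, $v_k/e_k$ is
asymptotic to Dirichlet minimizers, locally in $L^2$ and in energy. With the
supremum bound of Lemma~\ref{graph}, this gives (a) and the convergence of
measures.

\emph{Step 2: growth of the tilt.} Let
$e(x,\lambda)^2=\lambda^{-n}\int_{\bC_\lambda(x)}\delta^2$. By Step~1,
Theorem~\ref{almgren}(b) and contradiction, there is a fixed $s\in(0,1)$ such
that $e(x,s\lambda)\le s^{\kappa/2-1}e(x,\lambda)$ whenever $e(x,\lambda)$ and
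$|D\varphi_k|$ are small. Iterating, for $x\in B_{2/3}$,
\[
 e(x,\lambda)\le Ce_k\lambda^{\kappa/2-1}=o(1)\qquad\text{for }
 \lambda_k:=e_k^{1+\kappa/4}\le\lambda\le\tfrac18 .
\]

\emph{Step 3: supports.} Suppose $X_k=(x_k,z_k)\in\spt T_k$ and
$\Psi_k(X_k)\to(x_0,z_0)$. Let $\chi\ge0$ be smooth, supported near $z_0$, with
$\chi(z_0)=1$. Put $F_k=F_{\chi(\cdot/e_k)}$. We have $\lambda_k=o(e_k)$,
$e(x_k,\lambda_k)=o(1)$ and $\|T_k\|(\bB_{\lambda_k}(X_k))\ge|B_{\lambda_k}|$.
Hence the mean of $F_k$ on $B_{\lambda_k}(x_k)$ is at least $\frac14$ for large
$k$. By \eqref{bv}, Step~2 and the Poincar\'e inequality, its mean on
$B_\lambda(x_k)$ is at least $\frac14-C_\chi\lambda^{\kappa/2}$. Let
$k\to\infty$ and then $\lambda\to0$ to get $\sum_i\chi(v_i(x_0))>0$. Since the
support of $\chi$ is arbitrarily small, $(x_0,z_0)$ lies on the graph of $v$.
This proves (b).

For (c), let $\chi$ be a homogeneous polynomial of degree $j$. Pointwise,
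\[
 |\mathsf M(x-x')-\alpha\mathsf J(z-\varphi_k)|\le C|S^\perp Y_k|+C\delta^2 .
\]
By \eqref{bv}, $f=\sum_i\chi(v_i)$ satisfies $(x-x')\cdot Df=j\alpha f$. These
functions determine $v$.
\end{proof}

\section{Sheetings and their center manifolds}\label{s:center}

In Sections~\ref{s:center}--\ref{s:split} we assume the following.

\begin{hypothesis}\label{hyp}
$B\subset\R^n$ is an open ball, $K\subset B$ is nonempty and relatively closed,
and $\mu\in(0,1)$. The current $T$ is minimizing in $B\times\R^m$, has mass
ratios at most $2q$, and $\pi_\#T=q\llbracket B\rrbracket$. For each $Z\in K$
there is an affine map $a_Z$ with $|Da_Z|\le\epsilon_0/2$ and
\[
 |z-a_Z(x)|\le|x-Z|^{1+\mu}\qquad\text{for all }(x,z)\in\spt T .
\]
\end{hypothesis}

It follows that $|Da_Z-Da_{Z'}|\le C|Z-Z'|^\mu$ locally. Write
$g_Z=I+Da_Z^TDa_Z$. All statements below are local. We work so close to a point
of $K$ that the balls we use lie in $B$ and have small radii.

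Let $K_0\subset K$ be closed and put $r=\dist(\cdot,K_0)$.

\begin{definition}
A \emph{sheeting} over $B\setminus K_0$ is a finite covering space $\Sigma$ of
$B\setminus K_0$, together with minimizing currents $T_x$ in $\bC_{r(x)}(x)$ for
$x\in\Sigma$. These have positive degree and agree on overlaps for nearby $x$. As
$x$ runs over a fiber of the covering, they have disjoint supports and sum to
$T$.
\end{definition}

The covering has degree at most $q$. The \emph{trivial} sheeting has degree one.
We identify balls in $\Sigma$ with their images in $B$. The \emph{thickness} at
$x\in\Sigma$ is
\[
 d(x)=\operatorname{diam}\big(\spt T_x\cap\pi^{-1}(x)\big).
\]
Let $h(x,\lambda)$ be the minimum, over minimal graphs $\varphi$ on
$B_\lambda(x)$, of $\sup|z-\varphi|$ on $\spt T_x\cap\bC_\lambda(x)$. It does not
increase when the ball is replaced by a subball.

\subsection{Construction}
Fix $0<\eta\le\eta_0=10^{-4}$. Put $\ell=\eta r$ and $e(x)=h(x,8\ell)/\ell$.
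Choose a maximal family $x_i\in\Sigma$ such that the balls $B_{\ell_i/10}(x_i)$
are disjoint. A subscript $i$ denotes evaluation at $x_i$. Take a partition of
unity $\chi_i$ subordinate to the balls $B_{\ell_i}(x_i)$, with
$|D^j\chi_i|\le C\ell_i^{-j}$.

Apply Lemma~\ref{graph}(b) to an optimal graph on $B_{8\ell_i}(x_i)$, obtaining
$\varphi_i$ on $B_{4\ell_i}(x_i)$. The \emph{center manifold} $\M$ is the graph
over $\Sigma$ of $\psi=\sum\chi_i\varphi_i$. On $T_x$, the quantities
$p,\zeta,\cQ,\theta,\delta$ refer to the branch of $\M$ near $x$. Put
\[
 \bar e(x)=\max\{e_i:x_i\in B_{25\ell}(x)\},\qquad
 \|\zeta\|_x^2=\ell^{-n}\int_{\bC_{16\ell}(x)}|\zeta|^2d\|T_x\| .
\]
To bound the curvature of $\M$ independently of $\eta$, we assume
\begin{equation}\label{star}
 h(x,\lambda)\le C_0\lambda^4r^{\mu-3}\qquad
 \text{for }8\eta r\le\lambda\le8\eta_0r .
\end{equation}
For $\eta=\eta_0$ this follows from Hypothesis~\ref{hyp}, which fixes $C_0$.

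\begin{lemma}\label{center}
Suppose \eqref{star} holds at all points of $B_{25\ell}(x)$. Let $Z\in K_0$ be
nearest to $x$. Then over $B_{20\ell}(x)$, with $C$ independent of $\eta$:
\begin{itemize}
\item[(a)] $|D^j(\psi-a_Z)|\le Cr^{1+\mu-j}$ for $j\le3$, and
$\ell|\bH|+\ell^2|\nabla\bH|\le C\bar e^2$;
\item[(b)] $|\zeta|\le C\ell\bar e$, $\int\delta^2\le C\ell^n\bar e^2$ and
$\int\delta^3\le C\ell^n\bar e^{2+\gamma}$;
\item[(c)] $\int|\bar u-\psi|\le C\ell^{n+1}\bar e^2$, and some minimal graph
$\varphi$ satisfies $|D^j(\varphi-\psi)|\le C\ell^{1-j}\bar e^2$ for $j\le2$;
\item[(d)] $\frac12d(x)\le\ell e(x)\le C\|\zeta\|_x+C\ell\bar e^2$ and
$\|\zeta\|_x\le C\sup_{B_{16\ell}(x)}d+C\ell\bar e^{3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{star}, optimal graphs at consecutive dyadic scales $\lambda$ have
$j$-th derivatives differing by at most $C\lambda^{4-j}r^{\mu-3}$. Summing gives
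the first bound of (a) for each $\varphi_i$. Neighboring $\varphi_i$ are within
$C\ell\bar e^2$ of the same function $\bar u$ in the mean. So by interior
estimates,
\[
 |D^j(\psi-\varphi_i)|\le C\ell^{1-j}\bar e^2\quad\text{on }B_{\ell_i}(x_i),
 \qquad j\le4 .
\]
With Lemma~\ref{graph}, this gives (a), (b) and the first part of (c). For the
second part, solve the minimal surface system with boundary values $\psi$ by the
implicit function theorem. Lemma~\ref{graph}(a), applied to this solution, gives
the first part of (d).

For the last estimate, note that $\pi_\#\|T_x\|\le C\,dx+C\pi_\#(\delta^2\|T_x\|)$.
The points whose slice contains a negatively oriented point form a set of measure
at most $C\int\delta^2$. Over almost every other point, $\bar u$ lies in the
convex hull of the fiber, so
\[
 |z-\psi|^2\le2d^2+C\ell\bar e\,|\bar u-\psi| .
\]
Now integrate, using (b) and (c).
\end{proof}

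Take $\eta=\eta_0$. By (d), if $d\le Cr^a$ and $e\le Cr^b$, then
$e\le Cr^{\min\{a-1,3b/2\}}$. Starting from $b=\mu$, we obtain
\begin{equation}\label{boot}
 d\le Cr^a\ \text{locally}\quad\Longrightarrow\quad
 e\le Cr^{a-1}\ \text{locally}.
\end{equation}

\subsection{Variational identities}
For a function or tangent field $f$ on $\M$, let $\|f\|_i$ be the supremum of
$|f|+\ell_i|\nabla f|$ over $B_{2\ell_i}(x_i)$. Put
\[
 \mathcal E_i=\big(\bar e_i^{\,\gamma}+\eta^2r_i^{2\mu}\big)\,\bar e_i^2\,\ell_i^n .
\]
Below, integrals are with respect to $\|T\|$, and objects on $\M$ are evaluated
at $p(X)$.

\begin{lemma}\label{identities}
Let the function $f$ and the tangent field $V$ be compactly supported in the
region where Lemma~\ref{center} applies. Then
\begin{align}
 \Big|\int f\theta^2+\langle\nabla f,S\zeta\rangle\Big|
 &\le C\sum\mathcal E_i\|f\|_i,\label{O}\\
 \Big|\int\tfrac12\theta^2\dv V-\cQ\cdot\nabla V\Big|
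 &\le C\sum\mathcal E_i\ell_i^{-1}\|V\|_i,\label{I}\\
 \Big|\int|\zeta|^2\dv V+2\langle V,S\zeta\rangle\Big|
 &\le C\sum\mathcal E_i\ell_i\|V\|_i .\label{Ch}
\end{align}
\end{lemma}

\begin{proof}
Each $T_x$ is stationary. By a partition of unity we may therefore test with
fields that depend on the sheet. Testing with $f\zeta$ and using \eqref{divz}
gives \eqref{O}.

Next let $Y=(I-A_\zeta)V$. For $w\in\R^{n+m}$ and $w'=Dp(w)$,
\[
 D_wY=(I-A_\zeta)\nabla_{w'}V+A(w',Y)-A_{P^\perp w}V-(\nabla_{w'}A)_\zeta V .
\]
Take the trace over the tangent plane of $T$. The second and third terms cancel
up to $O(|A|^2|\zeta|\delta|V|)$. With the Codazzi equations we find
\begin{multline*}
 \dv_SY=\dv V-\cQ\cdot\nabla V-\nabla_V\bH\cdot\zeta\\
 +O\big(|A||\zeta|\delta^2|\nabla V|+|A|^2|\zeta|\delta|V|
 +|\nabla A||\zeta|(\delta^2+|A||\zeta|)|V|\big).
\end{multline*}
Locally $p_\#T_x$ is a constant multiple of $\llbracket\M\rrbracket$. Hence
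$\int Jp\,\dv V=0$, where the signed Jacobian is
\[
 Jp=1-\tfrac12\theta^2+\bH\cdot\zeta
 +O\big(\delta^3+|A||\zeta|\delta^2+|A|^2|\zeta|^2\big).
\]
Subtracting this from $\int\dv_SY=0$ gives \eqref{I}. Testing with $|\zeta|^2Y$
gives \eqref{Ch}.

In each case the errors are bounded by Lemma~\ref{center}(a),(b). Terms that
contain $\bH$, or are cubic in $(\zeta,\delta)$, give the factor
$\bar e^{2+\gamma}$. The others contain two curvature factors and give
$\eta^2r^{2\mu}\bar e^2$.
\end{proof}

\section{Unique continuation from a submanifold}\label{s:uc}

\begin{theorem}\label{uc}
Let $K_0$ be a $C^{1,\mu}$ submanifold of codimension $k\ge2$, possibly a point.
Let $\Sigma$ be a sheeting over $B\setminus K_0$ with $d\le C_jr^j$ locally for
every $j$. Then, near each point of $K_0$, every $T_x$ is a multiple of a minimal
graph $u$, and $|D^j(u-a_Z)|\le Cr^{1+\mu-j}$ for $j\le2$, where $Z\in K_0$ is a
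nearest point.
\end{theorem}

\begin{proof}
By \eqref{boot}, $h(x,8\eta_0r)\le C_jr^j$ for every $j$.

\emph{Step 1: the weight.} Fix $Z_0\in K_0$ and a small $\rho_0$. Patch the
functions $\dist_{g_Z}(\cdot,Z+T_ZK_0)$ with a Whitney partition of unity, to
obtain a smooth function $\mathsf r\simeq r$. On $B_{\rho_0}(Z_0)\setminus K_0$
put
\[
 t=\log\frac{\rho_0^2-|x-Z_0|^2}{\mathsf r},\qquad\varepsilon=e^{-\mu t}.
\]
The sets $\{t\ge s\}$ are tubes about $K_0$ which close up at
$\partial B_{\rho_0}(Z_0)$, and $r\le Ce^{-t}$.

Regard $t$ as a function on $\M$, and rescale a Whitney ball to unit size. Up to
an additive constant, $t$ is then $C\varepsilon$-close in $C^2$ to minus the
logarithm of the distance to a subspace of codimension $k$. The metric of $\M$ is
$C\varepsilon$-close to $g_Z$ in $C^1$. So $V_0=\nabla t/|\nabla t|^2$ satisfies
\begin{equation}\label{weight}
 \nabla V_0=-\Pi+O(\varepsilon),\qquad
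 \Delta t=\big(2-k+O(\varepsilon)\big)|\nabla t|^2,
\end{equation}
where $\Pi$ is an orthogonal projection of rank $k$.

Let $l=5+1/\gamma$, and consider the statement
\[
 \mathsf H(s,\tau):\qquad h(x,\lambda)\le\lambda^l\quad\text{whenever }
 t(x)\ge s\text{ and }8r/\tau\le\lambda\le8\eta_0r .
\]
We shall find $s_*$ and $\tau_*$ such that
\begin{equation}\label{step}
 \mathsf H(s,\tau)\Longrightarrow\mathsf H(s+\tau^{-1/2},2\tau)
 \qquad(s\ge s_*,\ \tau\ge\tau_*).
\end{equation}
This proves the theorem. Indeed, $\mathsf H(s,\tau_*)$ holds for large $s$, and
the losses $(2^j\tau_*)^{-1/2}$ are summable. So on a fixed tube,
$h(x,\lambda)\le\lambda^l$ for all small $\lambda$. By Lemma~\ref{center}(a),(b),
the functions $\psi$ then converge in $C^2_{\rm loc}$ as $\eta\to0$. The limit is
a minimal graph with the stated bounds, and it contains $\spt T_x$.

\emph{Step 2: a Carleman inequality.} Assume $\mathsf H(s,\tau)$ and construct
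$\M$ with $\eta=1/\tau$. On each ball of radius $100\ell$, $t$ varies by at most
$C_1/\tau$. Let $\chi$ be a smooth cutoff which vanishes on $(-\infty,C_1]$ and
equals $1$ on $[C_1+1,\infty)$. Define the following functions of $t$:
\begin{gather*}
 \Phi=t+e^{-\mu t/2},\qquad w=\chi(\tau(t-s))^2e^{\tau\Phi},\qquad
 b=e^{(k-2)t},\\
 W=\int_s^tbw,\qquad f=\int_s^tbw'=bw-(k-2)W .
\end{gather*}
Put $X_i=b_ie^{\tau\Phi_i}\ell_i^ne_i^2$. We write $\mathrm{Err}$ for any
quantity bounded by $C\tau^{-1}\sum_{t_i\ge s}\varepsilon_iX_i$, with $C$
independent of $s$ and $\tau$. Since $e$ vanishes to infinite order, all sums
converge, and a cutoff near $K_0$ can be removed in Lemma~\ref{identities}.

We test with $f$, $WV_0$ and $bw'\nabla t$. Since $W\le Cbe^{\tau\Phi}/\tau$, the
norms $\|f\|_i$, $\ell_i^{-1}\|WV_0\|_i$ and $\ell_i\|bw'\nabla t\|_i$ are at
most $Cb_ie^{\tau\Phi_i}$. By $\mathsf H(s,\tau)$,
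$\bar e^{\,\gamma}+\eta^2r^{2\mu}\le C\varepsilon/\tau$. So the errors in
Lemma~\ref{identities} are $\mathrm{Err}$. Put $G=|\zeta|^2|\nabla t|^2$, so that
$G\le C\tau^{-2}\bar e^2$. Then $\int\varepsilon W\theta^2$ and
$\int\varepsilon b|w'|G$ are $\mathrm{Err}$ as well.

Let $\nu=\nabla t/|\nabla t|$ and
$\mathcal I=-\int bw'\langle\nabla t,S\zeta\rangle$. From \eqref{I},
\eqref{weight} and $\cQ\cdot\Pi\le\theta^2$, and then from \eqref{O},
\[
 \int bw\,\cQ(\nu,\nu)\le\tfrac12\int f\theta^2+\mathrm{Err}
 =\tfrac12\mathcal I+\mathrm{Err}.
\]
From \eqref{Ch} and \eqref{weight}, $2\mathcal I=\int bw''G+\mathrm{Err}$.
Finally, $\langle\nu,S\zeta\rangle=-\langle S^\perp\nu,\zeta\rangle$ and
$|S^\perp\nu|^2=\cQ(\nu,\nu)$, so
\[
 \mathcal I\le\int bw\,\cQ(\nu,\nu)+\int b\,\frac{w'^2}{4w}\,G .
\]
Together these give
\begin{equation}\label{carleman}
 \int b\Big(w''-\frac{w'^2}{w}\Big)G\le\mathrm{Err}.
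\end{equation}

\emph{Step 3: absorption.} Where $\chi=1$, we have
$w''-w'^2/w=\frac14\mu^2\tau\varepsilon^{1/2}e^{\tau\Phi}$. In the transition
layer this expression is $O(\tau^2e^{\tau\Phi})$. By Lemma~\ref{center}(d),
$e_i^2\le C\ell_i^{-2}\|\zeta\|_{x_i}^2+C\bar e_i^4$, and
$\bar e_i^2\le C\varepsilon_i$. Multiplying \eqref{carleman} by $\tau$ and using
bounded overlap, we get
\[
 \sum_{t_i\ge s}\varepsilon_i^{1/2}X_i\le C\sum_{t_i\ge s}\varepsilon_iX_i
 +C\tau\sum_{s\le t_i\le s+C/\tau}X_i .
\]
For large $s_*$, the first sum on the right is absorbed by the left side. The
last term is at most $C\tau b(s)e^{\tau\Phi(s)}$.

Now $\Phi'\ge\frac12$, $\varepsilon^{-1}\le C/r$ and $e(x)\le C\bar e(x)$. Hence
\[
 h(x,8\ell)\le C(\tau/r)^{n}e^{-\sqrt\tau/4}\qquad
 \text{if }t(x)\ge s+\tau^{-1/2}.
\]
Take the geometric mean with the bound $h\le Cr^{n+2l}$. This gives
$h(x,8\ell)\le C\tau^{n/2}e^{-\sqrt\tau/8}r^l\le(4\ell)^l$ for large $\tau_*$,
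which proves \eqref{step}.
\end{proof}

\section{Frequency function and cylindrical blow-ups}\label{s:freq}

In this section and the next, we assume that one of the following holds.
\begin{itemize}
\item[(A)] $K$ is thick and $\Sigma$ is the trivial sheeting.
\item[(B)] $K$ is an $(n-2)$-dimensional $C^{1,\mu}$ submanifold and $\Sigma$ is
any sheeting over $B\setminus K$.
\end{itemize}
The \emph{order} $\alpha_0\ge1+\mu$ of $\Sigma$ is the supremum of the numbers
$a$ such that $d\le C\dist(\cdot,K)^a$ on each compact subset of $B$. We assume
that it is finite. Put $\sigma=\gamma\mu/8$ and $\alpha_\pm=\alpha_0\pm\sigma$.

For $Z\in K$, let $\M_Z$ be the center manifold with $\eta=\eta_0$, where we take
$K_0=\{Z\}$ in case (A) and $K_0=K$ in case (B). By \eqref{boot} and
Hypothesis~\ref{hyp},
\begin{equation}\label{apriori}
 \bar e\le Cr^{\alpha_--1},\qquad\bar e\le Cr^\mu,\qquad
 \ell\bar e^{3/2}\le Cr^{\alpha_+}.
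\end{equation}
Constants may now depend on $T$ and $\Sigma$, but they are locally uniform in
$Z$.

\subsection{Monotonicity}
Let $\widehat Z=(Z,a_Z(Z))$ and $\phi(s)=(1-s)_+^4$. At $X\in\M_Z$ put
$V=P(X-\widehat Z)$, and evaluate $\phi$ and $\phi'$ at
$|X-\widehat Z|^2/\rho^2$. Define
\[
 H_Z(\rho)=2\rho^{-n}\int|\phi'||\zeta|^2+\rho^{2\alpha_+},\qquad
 D_Z(\rho)=\rho^{2-n}\int\phi\,\theta^2+\alpha_+\rho^{2\alpha_+},
\]
and $N_Z=D_Z/H_Z$. Let $\mm(Z,\rho)$ be the supremum of $d$ over all sheets above
$B_\rho(Z)$.

\begin{lemma}\label{mono}
We have $\rho H_Z'/H_Z=2N_Z+O(\rho^\sigma)$ and
\begin{equation}\label{freq}
 \rho N_Z'\ge\frac{4\rho^{-n}}{H_Z}\int|\phi'|\,|S^\perp(V+N_Z\zeta)|^2
 -C\rho^\sigma(1+N_Z).
\end{equation}
Moreover,
\begin{equation}\label{compare}
 \mm(Z,\rho)^2\le CH_Z(10\rho),\qquad
 H_Z(\rho)\le C\mm(Z,2\rho)^2+C\rho^{2\alpha_+}.
\end{equation}
\end{lemma}

\begin{proof}
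Put
\[
 E=2\rho^{-n}\int|\phi'|\langle V,S\zeta\rangle+\alpha_+\rho^{2\alpha_+},\qquad
 G=2\rho^{-n}\int|\phi'|\cQ(V,V)+\alpha_+^2\rho^{2\alpha_+}.
\]
By Lemma~\ref{center}(a), on the support of $\phi$ we have
$|V|^2=|X-\widehat Z|^2+O(\rho^{2+2\mu})$ and
$\nabla V=I+O(\rho^{1+\mu}r^{\mu-1})$.

Use \eqref{O} with $\phi$, \eqref{I} with $\phi V$, and \eqref{Ch} with
$\phi'V$. Since $K_0$ is a submanifold of codimension at least $2$, a cutoff near
it can be removed, and $\int_{B_\rho}r^{-1}dx\le C\rho^{n-1}$. By
\eqref{apriori},
\[
 |D_Z-E|+|\rho D_Z'-2G|+|\rho H_Z'-2E|\le C\rho^{2\alpha_-+\gamma\mu}
 \le C\rho^\sigma H_Z .
\]
Hence $\rho N_Z'=2(G-2N_ZE+N_Z^2H_Z)/H_Z+O(\rho^\sigma(1+N_Z))$. Expanding
$|S^\perp(V+N_Z\zeta)|^2$ gives \eqref{freq}.

The second inequality in \eqref{compare} follows from Lemma~\ref{center}(d) and
\eqref{apriori}. For the first, let $x$ lie over $B_\rho(Z)$ and let $Z'\in K_0$
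be nearest to it. Then $\M_{Z'}=\M_Z$. Since $H_{Z'}$ is almost increasing,
Lemma~\ref{center}(d) gives
$d(x)^2\le CH_{Z'}(4r)\le CH_{Z'}(4\rho)\le CH_Z(10\rho)$.
\end{proof}

Call $Z_0\in K$ \emph{steady} if $N_Z(\rho)$ has a limit
$\alpha\in(1,\alpha_+)$ as $(Z,\rho)\to(Z_0,0)$ with $Z\in K$.

\begin{lemma}\label{steady}
Steady points are dense in a nonempty relatively open subset of $K$.
\end{lemma}

\begin{proof}
By \eqref{freq}, $\mathcal N(Z)=N_Z(0+)$ exists. It lies in
$[\alpha_-,\alpha_+]$, because $\rho^{2\alpha_+}\le H_Z\le C\rho^{2\alpha_-}$.
For $|Z-Z_0|\le s^2/30$, Lemma~\ref{mono} gives
\[
 2\int_{s^2}^{s}N_Z(\rho)\frac{d\rho}\rho\le\log\frac{H_Z(s)}{H_Z(s^2)}+C
 \le\log\frac{H_{Z_0}(30s)}{H_{Z_0}(s^2/30)}+C .
\]
With almost monotonicity, this shows that
$\limsup_{(Z,\rho)\to(Z_0,0)}N_Z(\rho)\le\mathcal N(Z_0)$. In particular,
$\mathcal N$ is upper semicontinuous.

Suppose $\mathcal N\equiv\alpha_+$. Then $H_Z\le C\rho^{2\alpha_+}$ locally
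uniformly, so $d\le C\dist(\cdot,K)^{\alpha_+}$ by \eqref{compare}. This
contradicts the definition of $\alpha_0$. So $\{\mathcal N<\alpha_+\}$ is open
and nonempty. By Baire's theorem, continuity points of $\mathcal N$ are dense in
it. They are steady, since $N_Z(\rho)\ge\mathcal N(Z)-C\rho^\sigma$.
\end{proof}

\subsection{Profiles}
Let $Z_0$ be steady. As $(Z,\rho)\to(Z_0,0)$ we have
$\rho^{2\alpha_+}=o(H_Z(\rho))$, since $\alpha<\alpha_+$. So
$\mm(Z,\rho)^2\simeq H_Z(\rho)$ by \eqref{compare}, and
\begin{equation}\label{doubling}
 C^{-1}s^{\alpha_+}\mm(Z,\rho)\le\mm(Z,s\rho)\le Cs\,\mm(Z,\rho)
 \qquad(0<s\le1).
\end{equation}

Let $(Z_k,\rho_k)\to(Z_0,0)$ and $\mm_k=\mm(Z_k,\rho_k)$. Rescale the domain by
$x\mapsto(x-Z_k)/\rho_k$, and divide heights over $\M_{Z_k}$ by $\mm_k$. Along a
subsequence, the rescaled sets $K$ converge to a closed set $K_\infty\ni0$. The
coverings converge to a covering of $\R^n\setminus K_\infty$.

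On each small ball of that covering, Lemma~\ref{center}(c),(d) and
\eqref{apriori} provide a minimal graph with the following properties. It is
within $C\mm_k$ of $T_x$. It is within $o(\mm_k)$ of $\bar u$ in the mean. It is
within $o(\mm_k)$, in the rescaled $C^1$ norm, of $\M_{Z'}$ for every $Z'\in K$
with $|Z'-Z_k|\le C\rho_k$. So Lemma~\ref{blowup} yields a locally Dirichlet
minimizing limit $v$ on the covering, with average zero, and the supports
converge. We call $v$ a \emph{profile} at $Z_0$.

\begin{lemma}\label{cyl}
There is a steady point $Z_0$ near which $K$ is flat without gaps, and at which
every profile has the following form. The set $K_\infty$ is an $(n-2)$-plane. In
$g_{Z_0}$-orthonormal coordinates $x=(\xi,y)\in\C\times K_\infty$, the map $v$ is
locally a sum of functions $\re(c\,\xi^\alpha)$, $c\in\C^m$, whose graphs are
disjoint or equal. On some sheet of the covering, $v$ has at least two distinct
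values.
\end{lemma}

\begin{proof}
Consider a profile at any steady point. By \eqref{doubling}, points over
$B_{\rho_k}(Z_k)$ where $d\ge\mm_k/2$ have distance at least $c\rho_k$ from $K$.
Since the supports converge, $v$ has two distinct values somewhere.

Let $x'\in K_\infty$ be the limit of rescaled points $Z_k'\in K$. Integrate
\eqref{freq} at $Z_k'$ over $[R\rho_k,2R\rho_k]$, with $R$ large and fixed. We
find radii at which $N_{Z_k'}\to\alpha$ and the integral term tends to $0$. By
the $C^1$ closeness noted above, the hypothesis of Lemma~\ref{blowup}(c) holds.
So $v$ is locally homogeneous of degree $\alpha$ about every point of $K_\infty$.

It follows that a nonzero harmonic branch of $v$ is invariant along the span of
$K_\infty$. If this span had dimension at least $n-1$, the branch would be
affine, which is impossible for $\alpha>1$. Hence $K_\infty$ lies in an
$(n-2)$-plane. By compactness, $K$ is $\epsilon$-flat near each steady point, for
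every $\epsilon>0$.

By Lemmas~\ref{nogaps} and~\ref{steady}, we can now choose a steady point $Z_0$
near which $K$ is flat without gaps. At this point $K_\infty$ is a whole
$(n-2)$-plane. The singular set of $v$ is invariant under dilations and under
translations along $K_\infty$. If nonempty it would have Hausdorff dimension at
least $n-1$, so it is empty by Theorem~\ref{almgren}(b). The stated form follows.
\end{proof}

Since the covering is finite, $\alpha$ is rational.

\section{Separation of the sheets}\label{s:split}

Lemma~\ref{cyl} divides $T$ into clusters at each small scale. A priori these
clusters could drift and regroup as the scale changes. We rule this out by
proving decay for the differences of their averages, which solve a nearly linear
equation whatever the multiplicities are.

Write $x=(\xi,y)\in\C\times\R^{n-2}$. For $c\in\C^l\setminus\{0\}$, let
\[
 \mathcal T_c=\big\{\re\big(b\,\xi^\alpha+\lambda(y)\,c\,\xi^{\alpha-1}\big):
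 b\in\C^l,\ \lambda\colon\R^{n-2}\to\C\text{ affine}\big\}.
\]
For $Z=(\xi_Z,y_Z)$, let
$\Omega(Z,\rho)=\{\rho<|\xi-\xi_Z|<4\rho,\ |y-y_Z|<4\rho\}$. Functions on this
set, or on $\{\xi\ne0\}$, are understood to be defined on its $q!$-fold cyclic
cover. Every covering of degree at most $q$ becomes trivial there.

\begin{lemma}\label{liouville}
Let $\alpha>1$ with $q!\,\alpha\in\mathbb Z$, and let $w$ be harmonic on
$\{\xi\neq0\}$. Suppose that on every $\Omega(Z,\rho)$ with $\xi_Z=0$, $w$ is
within $C\rho^\alpha$ of an element of $\mathcal T_c$ in the mean. Then
$w\in\mathcal T_c$.
\end{lemma}

\begin{proof}
Between overlapping regions of comparable size, the parameters $b$ and $D\lambda$
change by at most $C$, and $\lambda(y_Z)$ by at most $C\rho$. Let $R=2+|x|$. Pass
through such regions from $\Omega(0,1)$ up to scale $R$, and then down to $x$.
This gives
\begin{equation}\label{growth}
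 |w(x)|\le C|\xi|^{\alpha-1}R\log R .
\end{equation}
So $w$ is locally bounded. Since $\{\xi=0\}$ has zero capacity, the Caccioppoli
inequality holds across it for $w$ and for its difference quotients in $y$.
Iterating on large balls gives $D_y^jw=0$ for large $j$. By \eqref{growth}, $w$
is then affine in $y$. Its coefficients are harmonic in $\xi$, so they are finite
sums of terms $\re(b\,\xi^\nu)$ with $\nu\ge0$.

The space $\mathcal T_c$ is invariant under dilations about any point $Z$ of the
axis. By the hypothesis at all scales, each homogeneous part of $w$ about $Z$ of
degree other than $\alpha$ lies in $\mathcal T_c$. The part of degree $\alpha$
about $0$ has the form $\re(b\,\xi^\alpha+\sum y_jb_j\xi^{\alpha-1})$. Comparing
the parts of degree $\alpha-1$ about different points $Z$ shows that
$b_j\in\C c$.
\end{proof}

\begin{theorem}\label{split}
Assume {\rm(A)} or {\rm(B)}, and suppose $\Sigma$ has finite order. Then there is
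a ball $B'$ centered on $K$ in which $K$ is an $(n-2)$-dimensional $C^{1,\mu'}$
submanifold for some $\mu'>0$. Over $B'\setminus K$ there is a sheeting of
strictly larger degree which refines $\Sigma$. Distinct new sheets within one old
sheet are at vertical distance comparable to $\dist(\cdot,K)^\alpha$, for a
rational $\alpha>1$.
\end{theorem}

\begin{proof}
Take $Z_0$ from Lemma~\ref{cyl}. For a profile at $Z_0$, count its distinct
values over a point, separately on each sheet of the covering. Choose a profile
for which this number $J$ is largest. Then $J$ exceeds the degree of $\Sigma$.

Let this profile arise from $(Z_k,\rho_k)$. For each $k$, use the rescaled
coordinates $(\xi,y)$ of Lemma~\ref{cyl}, in which $(Z_k,\rho_k)$ becomes
$(0,1)$. List the differences of all ordered pairs of distinct values on a common
sheet as one vector $\re(c_*\xi^\alpha)$. Each of these differences has length at
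least $c_0|\xi|^\alpha$, for some $c_0>0$. Below, $o(1)$ refers to $k\to\infty$.

Call a pair $(Z,\rho)$ with $Z\in K$ \emph{$\varsigma$-good} if:
\begin{itemize}
\item[(i)] $|\xi-\xi_Z|\le\varsigma\rho$ on $K\cap B_{10\rho}(Z)$;
\item[(ii)] over $\Omega(Z,\rho)$, the currents $T_x$ split into $J$ clusters in
total, with disjoint supports, which can be labeled by the values of the chosen
profile;
\item[(iii)] any two points in one fiber of $T_x$ differ by the corresponding
component of $\mm_k\re(c_*(\xi-\xi_Z)^\alpha)$, or by $0$ if they lie in the same
cluster, up to an error $\varsigma\mm_k\rho^\alpha$.
\end{itemize}
At such a pair, let $U$ be the vector of differences of the averages of the
clusters, divided by $\mm_k$.

A \emph{model} at $(Z,\rho)$ is a function $\re(c\,\tilde\xi^\alpha)$. Here
$\tilde\xi\colon\R^n\to\C$ is affine, $\partial_1\tilde\xi=1$,
$g_Z^{ij}\partial_i\tilde\xi\,\partial_j\tilde\xi=0$, and
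$(\tilde\xi(Z)/\rho,D\tilde\xi)$ lies in a small fixed neighborhood of
$(0,D\xi)$. Models are $g_Z$-harmonic. They are smoothly parameterized by $c$,
$\tilde\xi(Z)/\rho$ and $D_y\tilde\xi$. The functions $\xi^\alpha$,
$\xi^{\alpha-1}$ and $y_j\xi^{\alpha-1}$ are linearly independent. So near $c_*$
this parameterization is bi-Lipschitz into $L^1$ of any fixed open part of the
rescaled region. In coordinates adapted to a model, the tangent space at that
model is $\mathcal T_c$.

Let $\omega(Z,\rho)$ be $\rho^{-\alpha}$ times the least mean distance on
$\Omega(Z,\rho)$ from $U$ to a model. It does not depend on the labeling. The
\emph{$\Lambda$-neighbors} of $(Z,\rho)$ are the pairs $(Z',\rho')$ with
$Z'\in K$, $|Z'-Z|\le\Lambda\rho$ and $\Lambda^{-1}\le\rho'/\rho\le\Lambda$.

\emph{Step 1: good pairs are nearly exact.} Take a sequence of
$\varsigma_0$-good pairs with $|Z|\le2$, $\rho\le1$ and $k\to\infty$, where
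$\varsigma_0$ is small and fixed. In the original variables they tend to
$(Z_0,0)$. With heights divided by $\mm_k\rho^\alpha$, a subsequence converges to
a multiple of a profile. The multiple is positive and finite by (iii). By
maximality of $J$, each cluster converges to a single value.

Hence, uniformly over such pairs, $\omega=o(1)$, and an optimal model has
$\tilde\xi(Z)=o(\rho)$. Also, for each fixed $\Lambda$, every $\Lambda$-neighbor
is $\varsigma'$-good, where
\begin{equation}\label{good}
 \varsigma'=C\big(|c-c_*|+|D\tilde\xi-D\xi|\big)+o(1).
\end{equation}
Here $C$ is independent of $\Lambda$, since profiles are homogeneous and
cylindrical. Fix $\varsigma\ll\varsigma_0$, and let ``good'' mean
$\varsigma$-good.

\emph{Step 2: a maximum principle.} We claim that there is $\Lambda\ge2$ such
that, for large $k$ and all good pairs with $|Z|\le2$ and $\rho\le1$,
\begin{equation}\label{max}
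 \omega(Z,\rho)\le\tfrac12\sup_{\Lambda\text{-neighbors}}\omega
 +\Lambda(\rho\rho_k)^\mu .
\end{equation}

On a Whitney ball, all clusters of $T_x$ lie within $C\mm_k\rho^\alpha$ of one
minimal graph. By Lemma~\ref{graph}(b), their averages are minimal graphs up to a
relative error $C(\rho\rho_k)^\mu$. Subtract the equations
$g^{ij}(D\varphi)D_{ij}\varphi=0$ for two of these graphs. It follows that, on a
smaller ball, $U$ is within $C(\rho\rho_k)^\mu\rho^\alpha$ of a $g_Z$-harmonic
function in the mean.

If the claim fails, we obtain counterexamples with $\Lambda\to\infty$ and with
$k$ arbitrarily large in terms of $\Lambda$. Write $\omega=\omega(Z,\rho)$. Then
$(\rho\rho_k)^\mu=o(\omega)$, and the value at each neighbor is at most
$2\omega$. Rescale $(Z,\rho)$ to $(0,1)$, subtract the optimal model from $U$,
and divide by $\omega$.

By chaining overlapping regions, the optimal parameters at any fixed neighbor
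differ from those at $(Z,\rho)$ by $O(\omega)$. The metrics differ by
$o(\omega)$. So the quotients are locally bounded in $L^1$, and they are harmonic
up to $o(1)$. A subsequence converges in $L^1_{\rm loc}$ to a harmonic function
$w$ off the limit axis. In coordinates adapted to that axis, $w$ satisfies the
hypothesis of Lemma~\ref{liouville}. So $w$ is tangent to the family of models.
Moving the optimal model by $\omega w$ reduces the distance to $o(\omega)$, a
contradiction.

\emph{Step 3: goodness persists.} Fix $Z_1\in K\cap B_{1/2}$. For $s\in(0,1]$
let
\[
 \mathcal F_s=\{(Z,\rho):Z\in K,\ \rho_-\le\rho\le1\},\qquad
 \rho_-=\max\{s,|Z-Z_1|^2\}.
\]
The pairs in $\mathcal F_1$ are $o(1)$-good, by the choice of $(Z_k,\rho_k)$.
Suppose all pairs in $\mathcal F_s$ are good. A chain of $j$ successive neighbors
starting at $(Z,\rho)$ stays in $\mathcal F_s$ if
$\Lambda^{3j}\le c\min\{\rho/\rho_-,1/\rho\}$. Iterating \eqref{max} and using
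Step~1, we get, for some $\mu'=\mu'(\Lambda,\mu)\in(0,\mu)$,
\begin{equation}\label{decay}
 \omega(Z,\rho)\le o(1)\big(\rho^{\mu'}+(\rho_-/\rho)^{\mu'}\big)
 \qquad\text{on }\mathcal F_s .
\end{equation}

Sum this over dyadic $\rho$ with $Z$ fixed. We find that the optimal parameters
$(c,D\tilde\xi)$ are within $o(1)$ of $(c_*,D\xi)$ on $\mathcal F_s$, uniformly
in $s$ and $Z_1$. Each pair in $\mathcal F_{s/2}$ is a neighbor of a pair in
$\mathcal F_s$, so it is good by \eqref{good}. Fix one large $k$. By induction,
all pairs with $Z\in K\cap B_{1/2}$ and $\rho\le1$ are good, and they satisfy
$\omega(Z,\rho)\le\rho^{\mu'}$.

\emph{Step 4: conclusion.} As $\rho\to0$, the optimal functions $\tilde\xi$ at
$(Z,\rho)$ converge to an affine function $\tilde\xi_Z$ with $\tilde\xi_Z(Z)=0$.
If $|Z-Z'|=\rho$, then $|\tilde\xi_Z-\tilde\xi_{Z'}|\le C\rho^{1+\mu'}$ on
$B_\rho(Z)$. By Whitney's extension theorem, these are the jets of a $C^{1,\mu'}$
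submersion to $\C$ that vanishes on $K$. Since $K$ has no gaps, it coincides near
$0$ with the zero set of this submersion.

Each $x\notin K$ near $0$ lies in $\Omega(Z,\dist(x,K)/2)$, where $Z\in K$ is a
nearest point. By (iii), two points in a fiber of $T_x$ belong to the same
cluster exactly when their distance is less than $c_1\mm_k\dist(x,K)^\alpha$.
Here $c_1$ is a constant with $\varsigma\ll c_1\ll c_0$. So the local splittings
agree on overlaps. They form a sheeting of degree $J$ with the stated separation.
\end{proof}

\section{Proof of the structure theorem}\label{s:main}

\begin{theorem}\label{flat}
Assume Hypothesis~\ref{hyp}. Suppose either that $K$ is an $(n-2)$-dimensional
$C^{1,\mu}$ submanifold, or that $K$ is thick and $K\subset\pi(\sing T)$. Then,
over some neighborhood of some point of $K$:
\begin{itemize}
\item[(a)] $\Gamma=\spt T\cap\pi^{-1}(K)$ is an $(n-2)$-dimensional $C^{1,\mu'}$
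submanifold, and $T$ decomposes as in Definition~\ref{ordinary}{\rm(ii),(iii)};
\item[(b)] any two distinct local sheets $u_1,u_2$ of $T$ satisfy
$|u_1-u_2|\simeq\dist(\cdot,K)^\alpha$, with a rational $\alpha>1$ that is
unchanged under continuation of the pair.
\end{itemize}
\end{theorem}

\begin{proof}
Start with the trivial sheeting. In the second case its order is finite.
Otherwise Theorem~\ref{uc}, with $K_0=\{Z\}$, would make $T$ a multiple of a
$C^1$ minimal graph near $\widehat Z$, and so regular there. Thus
Theorem~\ref{split} applies in case (A). After shrinking $B$ and decreasing
$\mu$, we are in case (B).

Apply Theorem~\ref{split} again as long as the order is finite. The degree
increases each time and is at most $q$. So we reach a sheeting of infinite order.
By Theorem~\ref{uc} with $K_0=K$, each $T_x$ is then a multiple of a minimal
graph $u$. The separation estimates in Theorem~\ref{split} give (b).

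By Whitney's theorem for the jets $a_Z$, the set $\Gamma$ is a $C^{1,\mu'}$
submanifold. After a rigid motion, $K=\{(g(y),y)\}$. Over
$\{(g(y)+\xi,y):0<|\xi|<\rho,\ |y|<\rho\}$, each component of $\Sigma$ is a
cyclic covering of some degree $q_j$. It is therefore parameterized by
$(w,y)\mapsto(g(y)+w^{q_j},y)$. Put $f_j(w,y)=u(g(y)+w^{q_j},y)$. The estimates
in Theorem~\ref{uc} show that $f_j$ extends to a $C^{1,\mu'}$ function across
$\{w=0\}$. Distinct sheets have disjoint supports. Hence the parameterizations
are injective, and their images meet only in $\Gamma$.
\end{proof}

Suppose $T$ decays uniformly on a closed set $F$. By the supremum estimate for
the distance to a plane, Hypothesis~\ref{hyp} holds near any point of $F$, with
$K=\pi(F)$, after a rigid motion and a dilation.

\begin{proof}[Proof of Theorem A]
Ordinary points form a relatively open subset of $\sing T$, so $\mathcal X$ is
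closed. Suppose its dimension exceeds $n-3$. By Theorem~\ref{almgren}(c) its
dimension is $n-2$, so it contains a compact thick set $K$. We shall find an
ordinary point in $K$, which is a contradiction. We may pass freely to nonempty
relatively open subsets of $K$. If $T$ decays uniformly on one of them, we are
done by Theorem~\ref{flat}. So assume that it does not.

\emph{Step 1: a non-planar point.} By Theorem~\ref{kw}(b), points of integer
density are dense in $K$. Let $q\ge2$ be the least integer density on $K$. By
upper semicontinuity, $\Theta\ge q$ on $K$, and after restriction also
$\Theta<q+\frac14$.

Fix $\epsilon\ll\epsilon_1$. By our assumption and Theorem~\ref{kw}(a), $K$ is
$\epsilon$-flat near one of its points. By Lemma~\ref{nogaps}, we may assume that
it is $\epsilon$-flat without gaps. Again by our assumption, the set $\mathcal B$
of Theorem~\ref{kw}(b) is not dense in $K$. So $K\cap\mathcal S$ has positive
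$\mathcal H^{n-2}$ measure. Choose $Z_0\in K$ with tangent cone supported on some
$\bS_0\in\mathcal C_q$.

\emph{Step 2: uniform decay to cones.} Choose $\rho_0$ small, and let $Z\in K$
with $|Z-Z_0|\ll\rho_0$. We apply Theorem~\ref{dms} at $Z$ at the scales
$\vartheta^j\rho_0$, starting with $\bS_0$. Let us check that its hypotheses
persist.

As long as the iteration continues, the excess is small and the cone $\bS$ stays
close to $\bS_0$. Both errors are controlled by the initial excess. So the
distance to planes is bounded below. Moreover, the rescaled current is close to a
current supported on $\bS_0$ whose multiplicities are positive and have sum at
most $q$. That current has density less than $q$ off $V(\bS_0)$. By upper
semicontinuity, the rescaled set $K$ is therefore close to $V(\bS)$ in
$\bB_{3/4}$. Since $K$ has no gaps and $\epsilon\ll\epsilon_1$, the last
hypothesis of Theorem~\ref{dms} holds too.

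We obtain limit cones $\bS_Z$ close to $\bS_0$. Each is a union of at most $q$
planes containing an $(n-2)$-plane $V_Z$. By the excess decay and the
monotonicity formula, there is $\mu>0$ such that $\spt T\cap\bB_\rho(Z)$ lies
within $C\rho^{1+\mu}$ of $Z+\bS_Z$. Conversely, in $\bB_\rho(Z)$, the part of
$Z+\bS_Z$ at distance at least $2a\rho$ from its axis lies within
$C\rho^{1+\mu}$ of $\spt T$, at the scales of the iteration.

Now let $|Z-Z'|=\rho$. It follows that each plane of $Z+\bS_Z$ is within
$C\rho^{1+\mu}$ of a plane of $Z'+\bS_{Z'}$ in $\bB_\rho(Z)$. Planes near
distinct planes of $\bS_0$ determine the axis stably. Hence
\[
 \dist(Z',Z+V_Z)\le C\rho^{1+\mu},\qquad|V_Z-V_{Z'}|\le C\rho^\mu .
\]
By Whitney's theorem and the absence of gaps, $K$ is a $C^{1,\mu}$ submanifold
near $Z_0$.

\emph{Step 3: decomposition.} The cone $\bS_Z$ is the support of a minimizing
cone invariant along $V_Z$, so its planes meet only in $V_Z$. It depends
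continuously on $Z$. Choose $Z_1\in K$ at which the number of planes is largest,
and call these planes $P_1,\dots,P_N$. For $Z$ near $Z_1$, the cone $\bS_Z$ has
exactly one plane $P_{Z,j}$ near each $P_j$.

Let $X\in\spt T\setminus K$ be near $Z_1$, and let $Z\in K$ be nearest to $X$.
The direction of $X-Z$ is close to exactly one $P_j$. This divides
$\spt T\setminus K$ into $N$ disjoint relatively open sets, and so gives a
decomposition $T=\sum T_j$ near $Z_1$. Each $\partial T_j$ is a flat
$(n-1)$-chain supported in $K$, and hence vanishes \cite[4.1.20]{Fed}. So $T_j$
is minimizing. By Step~2, its support contains $K$ and it decays uniformly on
$K$, with planes $P_{Z,j}$.

Apply Theorem~\ref{flat} to $T_1,\dots,T_N$ in turn, each time passing to a
smaller open subset of $K$. Near a point of the last subset, $T$ is a sum of
disks as in Definition~\ref{ordinary}, which are smooth and pairwise disjoint off
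$K$. Since $K\subset\sing T$, the singular set there is exactly $K$. So this
point is ordinary.
\end{proof}

\end{document}
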